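\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\def\Int{\operatorname{Int}}
\def\fd{\pi_1}
\def\ve{\varepsilon}
\def\Sg{\Sigma}
\def\D{\Delta}
\def\La{\Lambda}
\def\hh{\mathbf{H}^3}
\def\zz{\mathbf{Z}}
\def\cx{\mathcal{X}}

\title{Geometric limits of isomorphic Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every geometric limit of hyperbolic structures on the interior of a compact orientable $3$-manifold $M$ is homeomorphic to an open subset of $M$. Each of its non-tame ends is isometric to an end of a geometric limit of quasi-Fuchsian manifolds. The boundary of $M$ may be compressible, and algebraic convergence is not assumed.
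\end{abstract}

\maketitle

A sequence of isomorphic Kleinian groups can converge geometrically to a much larger group. For quasi-Fuchsian groups uniformizing $\Sg\times I$, Kerckhoff and Thurston \cite{kt} found a limit whose quotient is the complement of a level curve in $\Sg\times(0,1)$. Brock \cite{br} found one whose quotient is the complement of a level subsurface. Both phenomena can occur infinitely often in a single limit, which is then infinitely generated and may have infinitely many ends.

Soma \cite{so} determined the topological types of the geometric limits of algebraically convergent quasi-Fuchsian groups. Their Kleinian manifolds are the complements in $\Sg\times I$ of certain closed unions of level curves and level subsurfaces. An embedding theorem for such limits is also due to Brock, Canary and Minsky \cite{bcm}. Ohshika and Soma \cite{os} removed the assumption of algebraic convergence, constructed bi-Lipschitz models, and classified the geometric limits of Kleinian surface groups up to isometry. They pose the corresponding problem for arbitrary deformation spaces. As far as I know, no embedding theorem was available in that generality, or even for Schottky groups of a fixed rank.

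This paper treats all finitely generated torsion-free Kleinian groups. In the three theorems below, $M$ is a compact orientable $3$-manifold, and $\{N_n\}$ is a sequence of hyperbolic manifolds homeomorphic to $\Int M$ which converges geometrically to $N=\hh/G$. We write $g_n$ for the approximating almost isometries from compact subsets of $N$ into $N_n$.

\begin{mtheorem}\label{A}
The limit $N$ is homeomorphic to an open subset of $\Int M$. If the $N_n$ are geometrically finite without $\zz$-cusps, then for every compact $K\subset N$ and all sufficiently large $n$, the map $g_n|K$ extends to a topological embedding of all of $N$ in $N_n$.
\end{mtheorem}

For example, every geometric limit of rank $g$ Schottky manifolds embeds in the handlebody of genus $g$, and hence in $S^3$.

Let $N_0$ be the complement of the cusps in $N$. An end of $N_0$ is \emph{tame} if it has a neighborhood $F\times[0,\infty)$, with $F$ a compact surface and $\partial F\times[0,\infty)\subset\partial N_0$. The second theorem reduces the study of all other ends to the quasi-Fuchsian case.

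\begin{mtheorem}\label{B}
There is a compact, properly embedded, $\fd$-injective surface $S\subset N_0$, possibly empty or disconnected and with $|\chi(S)|$ bounded in terms of $M$, such that each component $R$ of $N_0$ cut along $S$ satisfies one of the following.
\begin{enumerate}[\rm (i)]
\item $R$ has finitely many ends, all of them tame.
\item $R$ is isometric to a closed subset with compact frontier in $N'_0$, where $N'$ is a geometric limit of quasi-Fuchsian manifolds of a fixed genus. This genus is at most that of some component of $\partial M$.
\end{enumerate}
\end{mtheorem}

Thus the non-tame ends of limits of isomorphic Kleinian groups are, up to isometry, exactly those of limits of quasi-Fuchsian groups. By \cite[Theorem A, Corollary B]{os}, $N_0$ has countably many ends, and the models of Ohshika and Soma describe a neighborhood of each non-tame end.

The conformal boundary can also be included. Put $N^\natural=(\hh\cup\Omega(G))/G$.

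\begin{mtheorem}\label{C}
If $G$ is non-elementary, then $N^\natural$ is homeomorphic to $M'\setminus\cx$. Here $M'$ is a component of $M$ cut along finitely many disks, and $\cx$ is closed in $M'$. If the holonomies of the $N_n$ converge algebraically, one can take $M'=M$.
\end{mtheorem}

\begin{remark}
Cutting the limit into blocks along least area surfaces, and absorbing twists in the gaps between blocks, are ideas of Soma \cite{so}; see also \cite{os}. Proposition \ref{levels} is a variant of the unlinking theorems of Otal \cite{ot} and Souto \cite{sou}. Making a surface incompressible by deleting an obstacle is familiar from work on tameness, in particular \cite{cg}. Results related to Proposition \ref{tame}, under a lower bound on the injectivity radius, are due to Biringer and Souto \cite{bs}.
\end{remark}

For surface groups, \cite{so} and \cite{os} also prove a converse. I do not prove one for general $M$.

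\begin{problem}
Given $M$, determine which closed sets $\cx$ occur in Theorem \ref{C}.
\end{problem}

Section \ref{S1} lists the results we quote. Section \ref{S2} places the short geodesics of $N_n$ on level surfaces in boundedly many product regions. Section \ref{S3} shows that limits without new cusps are tame. These facts give a block decomposition of $N_0$ in Section \ref{S4}. The main theorems are proved in Sections \ref{S5} and \ref{S6}.

\section{Preliminaries}\label{S1}

All $3$-manifolds are orientable and all hyperbolic manifolds are complete. Fix $\ve>0$ less than the Margulis constant. \emph{Tubes} and \emph{cusps} are the components of the set of points lying on a non-trivial loop shorter than $\ve$. The convex core of $N$ is $C(N)$; if it is two-dimensional, $\partial C(N)$ means its double. The nearest point retraction onto $C(N)$ is $1$-Lipschitz, and the injectivity radius does not decrease along the outward normal rays of $C(N)$.

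We fix a non-principal ultrafilter and take all limits in $n$ along it. \emph{Statements involving $n$ are meant for almost all $n$}, where the set of these $n$ may depend on the compact sets fixed beforehand. In particular, any datum with finitely many possible values is constant. A statement which holds in this sense for every such ultrafilter holds for all large $n$.

Each cusp of a geometric limit $N$ is approximated either by cusps or by tubes whose core lengths tend to zero. In the second case we call it \emph{new}. We adjust $g_n$ near $\partial N_0$ so that it respects the boundaries of these thin parts.

We use the theory of Haken manifolds \cite{wa,jo} freely, together with the following results.

\begin{enumerate}[(1)]
\item \emph{Tameness} \cite{ag,cg}. If $\fd(N)$ is finitely generated, then $N_0$ has finitely many ends, all tame. Outside neighborhoods of the degenerate ends, $C(N)\cap N_0$ is compact.
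\item \emph{Covering} (Thurston, Canary \cite{ca}). Let $\widehat N\to N$ be a covering, with $\fd(\widehat N)$ finitely generated and $N$ of infinite volume. Each degenerate end of $\widehat N_0$ finitely covers an end of $N_0$, which is therefore tame. If $N$ is geometrically finite, so is $\widehat N$.
\item \emph{Density} \cite{ns,oh}; see also \cite{fps}. Each hyperbolic structure on $\Int M$ is both the algebraic and the geometric limit of a sequence of geometrically finite structures on $\Int M$ without $\zz$-cusps.
\item \emph{Drilling} \cite[Theorem 6.2]{bb}. For each $J>1$ there is $\ell>0$ with the following property. Let $N$ be geometrically finite without $\zz$-cusps, and let $L$ be a geodesic link of total length less than $\ell$. Then $N\setminus L$ has a geometrically finite structure without $\zz$-cusps which is $J$-bi-Lipschitz to that of $N$ outside the tubes about $L$. These tubes correspond to cusps.
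\item \emph{Uniform cores} \cite{bbcm}. Let $Q$ be compact with incompressible boundary. Every hyperbolic structure on $\Int Q$ has a compact core homeomorphic to $Q$ which essential annuli cut into two parts. One part is $2$-bi-Lipschitz to one of finitely many compact Riemannian manifolds determined by $Q$. The other consists of solid and thickened tori in the thin part.
\item \emph{Domination} \cite[Corollary 3]{th}. Let $\Sg$ be a closed surface of genus at least two, and let $\rho:\fd(\Sg)\to\mathrm{PSL}_2(\mathbf C)$ be any representation. The hyperbolic structures on $\Sg$ admitting a $\rho$-equivariant map to $\hh$ with Lipschitz constant less than $2$ form a connected open subset of Teichm\"uller space.
\item \emph{Embedded balls} \cite{bow}. If $N\cong\Int M$, the radius of a hyperbolic ball embedded in $C(N)$ is bounded in terms of $M$.
\end{enumerate}

\begin{lemma}\label{lift}
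Let $R\subset N_0$ be a connected submanifold which is closed as a subset and has compact frontier. Suppose $G'\subset G$ contains the image of $\fd(R)$, and put $N'=\hh/G'$. Then $R$ lifts isometrically to a closed subset of $N_0'$ with compact frontier. In particular, the ends of $R$ are tame if $G'$ is finitely generated.
\end{lemma}
\begin{proof}
Only the compactness of the frontier needs comment. A component of $R\cap\partial N_0$ which is non-compact or a torus carries its entire cusp group, so it lifts into $\partial N_0'$. The other components are compact and finite in number.
\end{proof}

\section{Sweepouts and short geodesics}\label{S2}

\subsection{Sweepouts}
Let $Z=\Int Q$ be a non-elementary geometrically finite manifold of infinite volume, with $Q$ compact. Let $\Sg$ be a non-torus component of $\partial Q$. A map $f:\Sg\to Z$ is \emph{admissible} if its Lipschitz constant is less than $2$ for some hyperbolic metric on $\Sg$. A \emph{sweepout} is a homotopy through admissible maps.

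\begin{lemma}\label{interp}
Homotopic admissible maps are joined by a sweepout.
\end{lemma}
\begin{proof}
By (6), the two metrics are joined by a path of metrics, each of which has an admissible map in the given class. A map remains admissible for nearby metrics, so finitely many maps suffice along the path. Two maps admissible for the same metric are joined by the geodesic homotopy. This is a sweepout because the distance function of $\hh$ is convex.
\end{proof}

Given a compact $K\subset C(Z)$, there is an admissible map homotopic to the inclusion of $\Sg$ in $Q\setminus K$. To construct it, take the part of the hyperbolic surface $\partial C(Z)$ facing $\Sg$, and push it slightly outward near $K$. Far up each $\zz$-cusp, join the two punctures by replacing their cusps with the collar of a very short geodesic. The Lipschitz constant can be kept arbitrarily close to $1$. We call the result a \emph{starting surface} for $K$. Outside the cusps it is as close to $\partial C(Z)$ as we like.

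An \emph{obstacle} is either the empty set or a finite connected graph $\D\subset\Int Z_0$ whose fundamental group has non-abelian image in $\fd(Z)$. Its complement is irreducible, hence aspherical.

\begin{lemma}\label{parab}
Let $\D$ be an obstacle such that $\Sg$ is $\fd$-injective in $Q\setminus\D$. The number of isotopy classes of simple loops on $\Sg$ which are homotopic in $Q\setminus\D$ into cusps is bounded in terms of $\fd(Q)$.
\end{lemma}
\begin{proof}
The number of cusps and the genus of $\Sg$ are bounded. Cut the exterior of $\D$ along disks until its boundary is incompressible, and consider its characteristic submanifold. If two such loops are homotopic into the same cusp, they are homotopic in $\Sg$ into this submanifold. Its frontier and its Seifert pieces account for a multicurve on $\Sg$. Apart from these curves, a cusp accounts for at most two loops, the two ends of a vertical annulus in an $I$-bundle.
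\end{proof}

\begin{lemma}\label{hit}
Fix starting surfaces for $K$, one for each non-torus component of $\partial Q$.
\begin{enumerate}[\rm (i)]
\item If $\Sg$ is compressible, some sweepout from its starting surface meets every obstacle or geodesic link $\D\subset K$ for which $\Sg$ is $\fd$-injective in $Q\setminus\D$.
\item If $\partial Q$ is incompressible, there are sweepouts from the starting surfaces which cover $K$ up to a set of volume at most $v(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $f$ be the starting surface, and let $\tau$ be the Dehn twist along the boundary of a compressing disk. Lemma \ref{interp} gives a sweepout from $f$ to $f\circ\tau$. If it misses $\D$, then $\tau_*$ is conjugation by an element $\gamma\in\fd(Q\setminus\D)$ normalizing $\fd(\Sg)$. The cover of $Q\setminus\D$ associated with $\fd(\Sg)$ has $H_2\cong\zz$, so it has at most two compact boundary components. Hence $\gamma^2\in\fd(\Sg)$. Then $\tau^2$ is homotopic to the identity, which is false.

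(ii) Take a triangulation of $Q$ which has one vertex on each boundary component and a loxodromic edge on each non-torus component. By Lemma \ref{parab}, it can be taken from a finite list depending on $Q$. Straighten it, with the vertices of the tori far up the cusps and the other boundary vertices in general position on the axes of the chosen edges. Each non-torus boundary component becomes a hyperbolic cone surface of cone angle at least $2\pi$; see \cite{ca}. It is admissible by the Ahlfors--Schwarz lemma. Join it to the starting surface by a sweepout.

The straight tetrahedra, the sweepouts, and homotopies to $\partial Q$ missing $K$ together represent the fundamental class of $(Q,\partial Q)$. So a point of $K$ missed by the sweepouts lies in one of boundedly many straight tetrahedra.
\end{proof}

\subsection{Level surfaces through short geodesics}
In this subsection, $\Int M$ has a geometrically finite structure of infinite volume without $\zz$-cusps. Let $L$ be a link of closed geodesics, each shorter than a small constant $\ell_0=\ell_0(M)$.

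Let $Q$ be isotopic to a component of $M$ cut along disks, and let $\La\subset\Int Q$ be a sublink of $L$. There are finitely many homeomorphism types of such $Q$. A \emph{$k$-annulus} for a component $\gamma$ of $\La$ is an embedded annulus in the exterior of $\La$ in $Q$, joining $\partial Q$ to a curve which winds $k\geq1$ times along the torus around $\gamma$.

\begin{lemma}\label{annulus}
Suppose that $\fd(Q)$ is non-abelian and that $\partial Q$ is incompressible in $Q\setminus\La$. Then one of the following holds.
\begin{enumerate}[\rm (i)]
\item Some component of $\La$ has a $1$-annulus.
\item $\partial Q$ is incompressible in $Q$, and the components of $\La$ are the cores of disjoint solid tori, each cut off from $Q$ by an essential annulus.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that a $k$-annulus exists for some $k$ if $\La\neq\emptyset$. Pass to the cover $Z$ associated with $\fd(Q)$. It is geometrically finite, and it is obtained from a lift of $Q$ by adding a collar. Take starting surfaces for $K=\La$.

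Some sweepout from one of them meets $\La$. If $\partial Q$ is compressible, this is Lemma \ref{hit}\,(i). Otherwise take $\gamma\subset\La$ and the core given by (5). If $\gamma$ misses the core, it is homotopic into $\partial Q$. If it meets the core and $\ell_0$ is small, its tube contains a non-trivial loop on the boundary of the core. In both cases a power of $\gamma$ lifts to the cover associated with a non-torus boundary component. In that cover, a sweepout between starting surfaces for the two sides meets the lifted geodesic, by degree. So an admissible surface in the required class meets $\gamma$, and Lemma \ref{interp} applies.

Choose $b$ so that each point of a hyperbolic surface of the relevant genus lies on an essential loop of length at most $b$. We may assume that the tubes about $\La$ have radius greater than $6b$. Stop the sweepout when it first comes within distance $3b$ of $\La$. The surface obtained is $\fd$-injective in $Z\setminus\La$, so it is not contained in a tube. Hence it has a point at distance exactly $3b$ from some $\gamma\subset\La$.

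The short essential loop through this point lies in the tube of $\gamma$. If it were null-homotopic in $Z$, it would bound a disk within distance $b$ of that point, hence in $Z\setminus\La$. So it is homotopic to a non-zero power of $\gamma$. This gives an essential singular annulus from $\partial Q$ to the torus around $\gamma$. Homotoping it into the characteristic submanifold yields an embedded annulus of the same slope.

Now assume that (i) fails. We show by induction on the number of components of $\La$ that $\partial Q$ is incompressible and that the components have mutually disjoint $k$-annuli, with $k\geq 2$ depending on the component. This implies (ii). The case $\La=\emptyset$ is trivial.

Let $V$ be a regular neighborhood of a component $\gamma$ together with a $k$-annulus, and let $A$ be the frontier of $V$. Let $X$ be the exterior of $\La\setminus\gamma$ in $Q$. The annulus $A$ is incompressible. It has no boundary compression in $V$, since $k\geq2$. It has none outside $V$: since $\partial Q$ is incompressible in $X\setminus\gamma$, such a compression would make $A$ boundary-parallel and $X$ a solid torus.

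By innermost disk and outermost arc arguments, a compressing disk for $\partial Q$ in $X$ can therefore be replaced by one missing $V$. Likewise, a disjoint family of annuli as above for the other components can be isotoped off $V$. Essential circles of intersection with $A$ do not occur, because distinct primitive closed geodesics have no homotopic powers. Thus $\La\setminus\gamma$ satisfies the same assumptions as $\La$, and the annuli given by induction can be moved off $V$.
\end{proof}

\begin{prop}\label{levels}
There are disjoint products $P=\Sg\times I$ in $\Int M$, boundedly many in terms of $M$, each with finitely many distinguished \emph{levels} $\Sg\times\{t\}$, $0<t<1$, such that the following hold.
\begin{enumerate}[\rm (i)]
\item The genus of $\Sg$ is at least two and at most that of some component of $\partial M$. Each level contains one component of $L$, and $L\cap P$ consists of these components. Each level minus $L$ is $\fd$-injective in $M\setminus L$.
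\item The fundamental groups of the components of $M\setminus L$ cut along the levels belong to a finite list depending only on $M$.
\item For each $P$ there is a sublink $L_P$ such that the open region between the first and last levels of $P$ misses $L_P$ and is $\fd$-injective in $M\setminus L_P$.
\end{enumerate}
\end{prop}
\begin{proof}
We shrink a possibly disconnected submanifold $Q$, beginning with $M$ minus a thin collar. Put $\La=L\cap Q$. If $\partial Q$ compresses in $Q\setminus\La$, cut $Q$ along a compressing disk. If it does not, but some $\gamma\subset\La$ has a $1$-annulus, push the corresponding component of $\partial Q$ inward along the annulus and across $\gamma$. This removes a collar which meets $L$ only in $\gamma$. Declare the surface through $\gamma$ in this collar to be a level. Continue until neither move is possible.

The number of cuts is bounded in terms of $M$. The collars removed from one boundary component, until that component is next cut, form one product $P$. So there are boundedly many products.

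At every stage $\partial Q$ is $\fd$-injective in $M\setminus\Int Q$, because $M$ is recovered from $Q$ by adding collars and $1$-handles. Just before a push it is also $\fd$-injective in $Q\setminus\La$. It is then $\fd$-injective in $M\setminus\La$, and hence in $M\setminus L$. This gives (i). For (iii), let $L_P$ be the link $\La$ just before the last push belonging to $P$.

At the end, each component of $Q$ with non-abelian fundamental group satisfies Lemma \ref{annulus}\,(ii). A Haken manifold with incompressible boundary has finitely many systems of disjoint non-parallel essential annuli up to homeomorphism \cite{jo}. So the exterior of $\La$ in such a component has one of finitely many types. Any other component either misses $L$ or is a solid torus meeting $L$ in its core. Each piece in (ii) is built from boundedly many of these exteriors, products and $1$-handles. This proves (ii).
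\end{proof}

\section{Limits without new cusps}\label{S3}

The aim of this section is the following.

\begin{prop}\label{tame}
Let $Z_n=\Int Q_n$ be geometrically finite manifolds of infinite volume with isomorphic fundamental groups. If they converge geometrically to $Z$ with no new cusps, then every end of $Z_0$ is tame.
\end{prop}

We need three lemmas. Write $r_n$ for the retraction onto $C(Z_n)$. The first lemma allows new cusps.

\begin{lemma}\label{neck}
Suppose that $Z$ is non-elementary, that $\D\subset Z$ is compact, and that $\partial Q_n$ is $\fd$-injective in $Q_n\setminus g_n(\D)$. Then essential loops of bounded length on $\partial C(Z_n)$ which are null-homotopic in $Z_n$ stay at bounded distance from the base points.
\end{lemma}
\begin{proof}
Such a loop bounds a disk of bounded diameter in $C(Z_n)$. Adding outward normal rays gives a singular compressing disk for $\partial Q_n$, which must meet $g_n(\D)$. So the loop is at bounded distance from $r_n(g_n(\D))$. This set stays bounded because $Z$ is non-elementary.
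\end{proof}

Let $\hat d$ be the pseudo-metric on a hyperbolic $3$-manifold which counts only the length of a path outside the tubes. Sets of bounded $\hat d$-diameter are relatively compact. When there are no new cusps, a $\hat d$-neighborhood of fixed radius about $g_n(K)$, with $K$ compact, lies in the image of a fixed compact subset of $Z$.

By a \emph{pleated map} we mean a map from a punctured surface which sends the punctures to cusps and the triangles of an ideal triangulation to non-degenerate ideal triangles. It induces a complete hyperbolic metric of finite area.

Let $f:F\to Z$ be admissible or pleated, and suppose $f(p)\in Z_0$. Remove from $F$ those components of its $\ve/2$-thin part whose holonomy is non-trivial and parabolic. The remaining component $F'$ which contains $p$ is the \emph{piece of $f$ at $p$}.

\begin{lemma}\label{pleat}
There is a constant $D=D(\chi(F),\ve)$ with the following property. Suppose that $\D$ is an obstacle, that $f$ is a $\fd$-injective map into $W=Z\setminus\D$, and that $\hat d(f(p),\D)>D$.
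\begin{enumerate}[\rm (i)]
\item The set $f(F')$ has $\hat d$-diameter at most $D$, and the thin annuli of $F'$ map essentially into tubes. Two loops of length at most $D$ at some point of $F'$ generate a non-elementary subgroup of $\fd(Z)$.
\item If $\partial F'\neq\emptyset$, then $f|\Int F'$ is homotopic in $W$ to a pleated map which meets $Z_0$ within $\hat d$-distance $D$ of $f(p)$.
\item Suppose that $f$ is pleated and $F'$ is a compact core of $F$. Then any flip of the triangulation is realized by a pleated map into $W$ which shares with $f$ a point of $f(F')\cap Z_0$. On compact cores, the two maps are homotopic within $\hat d$-distance $D$ of $f(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The piece consists of boundedly many thin annuli and thick parts of bounded diameter. A null-homotopic loop of bounded length bounds a disk of bounded diameter, and near $f(p)$ this disk misses $\D$. Moving out from $p$, we see in turn that no thin annulus of $F'$ is null-homotopic in $Z$. Each therefore maps into a tube, and the diameter bound follows. For the last assertion, apply the same argument to the commutator of two short non-commuting loops at a thick point.

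(ii) Choose an ideal triangulation of $\Int F'$ whose edges meet the thick part in boundedly many arcs of bounded length. Extend the image of each edge by vertical rays in the cusps. A lift of this image to $\hh$ lies in a chain of boundedly many convex sets: two rays, balls of bounded radius, and lifts of tubes. Its convex hull is within bounded distance of that chain, so it projects into $W$ if $D$ is large.

If the two ideal endpoints coincided, the edge would be homotopic in $W$ into a cusp. Two non-commuting peripheral elements of $\fd(F')$ would then commute in $\fd(W)$, which is impossible. So the edges can be straightened within $W$. The ideal triangles they span are uniformly thin and also lie in $W$. The two maps agree on fundamental groups, so they are homotopic in $W$. Each straightened edge leaves its first cusp at bounded $\hat d$-distance from $f(p)$.

(iii) If the lifted endpoints of the new edge coincided, the two triangles it crosses would be folded onto each other. The edge would then be homotopic into a cusp within $f(F)$, which is excluded as in (ii). So the flip takes place across a possibly flat ideal tetrahedron, which lies within a universal distance of the two old triangles. Any edge that is not flipped meets $Z_0$ and gives the common point.
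\end{proof}

\begin{lemma}\label{three}
Let $\D$ be an obstacle. Let $S_1,S_2,S_3$ be disjoint, compact, connected, two-sided surfaces of negative Euler characteristic, properly embedded in $W_0=Z_0\setminus\D$. Suppose that one component of their complement is adjacent to all three. Then there are no finite coverings $F\to S_i$, $i=1,2,3$, which are $\fd$-injective and mutually homotopic in $W_0$.
\end{lemma}
\begin{proof}
Suppose that there are. Then each $S_i$ is $\fd$-injective. An incompressible annulus properly embedded in $W_0$ is boundary-parallel in $Z_0$, and the solid torus it cuts off cannot contain $\D$. By the annulus theorem, the homotopies can therefore be taken to be maps
$$h:(F\times I,\partial F\times I)\to(W_0,\partial W_0).$$

Deform $h$ so that the preimage of $S=S_1\cup S_2\cup S_3$ is incompressible. Its components are then horizontal surfaces and boundary-parallel annuli \cite[Proposition 3.1]{wa}. The horizontal ones map to $S$ with non-zero degree, and the annuli with degree zero.

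The complementary region adjacent to two consecutive horizontal surfaces maps to a component $O$ of $W_0$ cut along $S$. Its degree can be computed over any side of $S$ in $\partial O$. Hence, if the two horizontal surfaces map to different sides, $O$ has exactly two sides.

So any two of the $S_i$ are joined by a chain of components having exactly two sides. But each $S_i$ borders at most one such component, since one of its sides faces the common component. A chain therefore involves only two of the surfaces, and the third is joined to neither, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
We use induction on the rank of $\fd(Z_n)$. Suppose that $e$ is a non-tame end. By Lemma \ref{lift}, no neighborhood of $e$ has its fundamental group mapped into a finitely generated subgroup of $\fd(Z)$. In particular $Z$ is non-elementary, which starts the induction.

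\smallskip
\emph{Step 1: obstacles.}
Suppose first that $\partial Q_n$ is compressible. We claim that every neighborhood $U$ of $e$ contains a graph $\D$ such that $g_n(\D)$ is an obstacle not carried by a proper free factor. Otherwise, we could choose proper free factors carrying larger and larger parts of $U$. Their geometric limit contains the image of $\fd(U)$ and has no new cusps. They have finitely many isomorphism types, so $e$ would be tame by induction and Lemma \ref{lift}.

Choose such graphs $\D_i$ tending to $e$. By the loop theorem, $\partial Q_n$ is $\fd$-injective in each $Q_n\setminus g_n(\D_i)$.

If $\partial Q_n$ is incompressible, then $Q_n$ has a fixed homeomorphism type $Q$, since only finitely many are possible \cite{jo}. In this case let the $\D_i$ be compact sets of volume greater than $2v(Q)$ tending to $e$.

\smallskip
\emph{Step 2: the end lies in the convex cores.}
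The surface $\partial C(Z_n)$ has boundedly many thick and thin components. By Lemma \ref{neck}, each of them lies in a cusp, a tube or a set of bounded diameter. Hence the limit of $g_n^{-1}(\partial C(Z_n))$ meets $Z_0$ in a compact set $K_0$.

Take a connected neighborhood $U$ of $e$ missing $K_0$. Its compact subsets are mapped either all into $C(Z_n)$ or all into its complement. In the second case, the limit of the retractions $r_n$ deforms $U$ into the union of $K_0$ and finitely many cusps. That union is carried by a finitely generated group, a contradiction. So the first case holds, and we may assume $\D_i\subset U$.

\smallskip
\emph{Step 3: an incompressible sweepout.}
Apply Lemma \ref{hit} to $K=g_n(\D_1\cup\dots\cup\D_{m_n})$, where $m_n\to\infty$ slowly.

In the compressible case, the sweepout meets all these graphs. Let $\D_n^*$ be the one whose first meeting time is latest, and keep only the part of the sweepout before that time. In the incompressible case, put $\D_n^*=\emptyset$, and choose one of the sweepouts which meets $g_n(\D_i)$ for infinitely many $i$.

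In both cases we obtain admissible maps $f_t$ homotopic to a boundary component $\Sg$ in $Q_n\setminus\D_n^*$. They are $\fd$-injective in $W_n=Z_n\setminus\D_n^*$, and they come arbitrarily close to $g_n(\D_i)$ for infinitely many $i$.

The index of $\D_n^*$ is constant or tends to infinity. So, after shrinking $U$, the images of its compact subsets are at $\hat d$-distance more than $D$ from $\D_n^*$. By Step 2, they also miss the starting surface $f_0$.

\smallskip
\emph{Step 4: test surfaces.}
Consider the multicurves on $\Sg$ whose components are homotopic into cusps in $Q_n\setminus\D_n^*$, including the empty one. A \emph{type} is a complementary component of such a multicurve. By Lemma \ref{parab}, the types can be indexed by a fixed finite set.

A \emph{test surface} of type $\Sg$ is one of the maps $f_t$. A test surface of another type $F$ is a pleated map into $W_n$ homotopic to the inclusion of $F$ in $Q_n\setminus\D_n^*$. A type \emph{occurs} at $x\in Z_0$ if test surfaces of that type pass through points $g_n(x_n)$, with $x_n\to x$ in $Z_0$.

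By Step 3, the type $\Sg$ occurs at points tending to $e$. Let $F$ be minimal under inclusion among the types with this property. Shrink $U$ so that no smaller type occurs within $\hat d$-distance $2D$ of it. By Lemma \ref{pleat}\,(ii), the piece of a test surface of type $F$ at a point over a compact subset of $U$ is a compact core of $F$.

Pulled back to $Z$, this piece carries a conjugacy class of finitely generated subgroups of $\fd(Z)$. We record two facts.
\begin{enumerate}[(a)]
\item The pieces meeting a given compact subset of $U$ carry only finitely many classes.
\item If pieces carrying one class $H$ tend to an end $e'$, then $e'$ is tame.
\end{enumerate}
For (a), Lemma \ref{pleat}\,(i) shows that the pieces lie in a fixed compact set and that their thin annuli have bounded width. So their groups are generated by loops of bounded length.

For (b), lift the pieces to $\hh/H$. By Lemma \ref{pleat}\,(i), each lift has a point with two loops of bounded length generating a non-elementary group. These points are at bounded distance from the non-cuspidal part of the convex core, and they leave every compact set. A subsequence thus exits a degenerate end, and the covering theorem applies.

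\smallskip
\emph{Step 5: finding tame ends.}
If $F=\Sg$, let $f^0=f_0$. Otherwise let $f^0$ be a test surface of type $F$ occurring at some point of $U$. Let $U'\subset U$ be any neighborhood of $e$ small enough to be missed by $f^0$.

We move a test surface occurring in $U'$ towards $f^0$. If $F=\Sg$, we run the sweepout backwards in small steps. Otherwise we use a sequence of flips joining the two triangulations \cite{ha}. By Step 4 and Lemma \ref{pleat}, the next step is possible as long as the current surface meets a fixed compact subset of $U'$. Each step moves the piece a bounded $\hat d$-distance and preserves the class it carries.

The chain cannot reach $f^0$ in this way. So there are two possibilities. It may arrive, within a compact set independent of $n$, in a fixed compact neighborhood of the frontier of $U'$. Or it may leave every compact subset of $U'$ before arriving there.

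Start such chains at points tending to $e$. If the first possibility held for infinitely many of these points, then (a) and (b) would show that $e$ is tame. So the second holds for some point. By (b), $U'$ then has a tame end $e'$ such that $F$ occurs at points tending to $e'$.

Repeating this with smaller $U'$, we find three distinct such ends, with disjoint neighborhoods $S_i\times[0,\infty)\subset U$. A piece far out in the $i$th end projects to a $\fd$-injective boundary-preserving map $F\to S_i$. This map is homotopic to a finite covering. The three coverings $F\to g_n(S_i)$ are $\fd$-injective and mutually homotopic in $W_n$. This contradicts Lemma \ref{three}.
\end{proof}

\section{Block decomposition of the limit}\label{S4}

We return to the sequence $N_n\to N$. If $G$ is elementary, Theorems \ref{A} and \ref{B} follow from tameness. If the $N_n$ have finite volume, all three theorems follow from Mostow--Prasad rigidity. We exclude these cases. By density and a diagonal argument, we may assume that the $N_n$ are geometrically finite without $\zz$-cusps. This replacement preserves algebraic convergence when it holds.

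Enumerate the new cusps of $N$. Let $L_n$ consist of the cores of the tubes approximating the first $k_n$ of them. We let $k_n\to\infty$ so slowly that the total length of $L_n$ tends to zero. By (4), the drilled manifolds $Y_n=N_n\setminus L_n$ converge to $N$ with no new cusps.

We use the drilling map to identify $(Y_n)_0$ with a subset of $N_n$. The two systems of approximating maps are $C^0$-close on compact sets. After changing the identification by a small homeomorphism \cite{ek}, we may assume that they agree.

\subsection{Columns in $N_n$}
Apply Proposition \ref{levels} to $L_n$. Let $V$ be a regular neighborhood of $L_n$ and the tori of $\partial M$. Call the components of the levels outside $V$ \emph{faces}.

Suppose that a non-peripheral loop in a face is homotopic into $\partial V$ in the exterior of $V$. Cut the homotopy along the faces and apply the annulus theorem. This gives an embedded annulus from $\partial V$ to a non-peripheral curve in some face, with interior disjoint from all faces. Add a neighborhood of it to $V$. This changes $V$ by an isotopy and splits a face along that curve. After finitely many such steps, the faces are $\fd$-injective and have no accidental parabolics in $Y_n$. By an ambient isotopy, we may assume that the exterior of $V$ is $(Y_n)_0$.

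Thicken the levels to disjoint products in which $V$ is vertical. Shrink each $P$ so that it begins and ends with a thickened level. The closed regions between consecutive thickened levels are the \emph{slabs}.

Some components of a slab minus $V$ may be products joining a lower face to an upper face. Their sides are incompressible spanning annuli, so we can choose the product structure of the slab to make them vertical \cite{wa}. A \emph{column} of $N_n$ is a component of the union of these products and the thickened faces. It has the form $F\times J$ in $P=\Sg\times I$, where $F\subset\Sg$ is a subsurface and $J$ is a closed interval.

The number of mutually parallel columns is bounded. Indeed, consecutive parallel columns cobound a product region. If this region lay in a slab, its two faces would be at opposite ends of the slab, and it would itself be part of a column. So it lies outside the products $P$. Only boundedly many faces lie in their boundaries.

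\begin{prop}\label{blocks}
After ambient isotopies of the products and columns of $N_n$, there is a locally finite family of disjoint compact products $F\times I\subset N_0$, also called columns, with the following properties.
\begin{enumerate}[\rm (i)]
\item On every compact subset of $N_0$, their union is the preimage under $g_n$ of the columns of $N_n$. Each of them is mapped onto a column by a product map.
\item Each \emph{block}, that is, the closure of a complementary component of the columns of $N_0$, has finitely many faces and finitely many ends. These ends are tame.
\item The injectivity radius of $N_n$ is uniformly bounded on its columns.
\end{enumerate}
\end{prop}
\begin{proof}
Truncate $(Y_n)_0$ along a convex surface far outside the convex core. Modify the metrics of $(Y_n)_0$ and $N_0$ by one fixed formula, so that they are products near the cusp boundaries.

For each column, take a least area surface properly homotopic to its face. By \cite{fhs}, each such surface is embedded or doubly covers an embedded one-sided surface, and any two are disjoint or coincide. So the columns can be isotoped into arbitrarily thin neighborhoods of these surfaces.

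Their areas are uniformly bounded. To see this, realize a face by a pleated map and cut off the $\ve/2$-cusps of the surface. Since there are no accidental parabolics, the rest enters the cusps of $Y_n$ only to a bounded depth. Projecting it to $(Y_n)_0$ gives a competitor of bounded area.

The monotonicity formula now gives (iii). It also shows that a surface meeting $g_n(K)$, with $K$ compact, stays in the image of a fixed compact set. Stable minimal surfaces have bounded curvature \cite{sc}, also at the boundary by reflection. Hence the surfaces meeting $g_n(K)$ fall into boundedly many homotopy classes. By the bound on parallel columns, they are bounded in number.

These surfaces therefore converge smoothly to a locally finite family of compact embedded surfaces in $N_0$, any two of which are disjoint or equal. Choose disjoint regular neighborhoods of the limit surfaces. Each contains a bounded number of horizontal columns, which can be isotoped to a position independent of $n$. This proves (i).

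Every compact connected subset of a block $B$ maps into one of the pieces in Proposition \ref{levels}\,(ii). Such a piece has boundedly many faces, so $B$ has compact frontier. The pieces are $\fd$-injective in $Y_n$. The corresponding covers are geometrically finite and have isomorphic fundamental groups. Based in $B$, they converge with no new cusps to a manifold whose group contains the image of $\fd(B)$.

By Proposition \ref{tame} and Lemma \ref{lift}, the ends of $B$ are tame. Tame ends are isolated and the space of ends is compact, so there are finitely many.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{S5}

Given a compact $K\subset N$, choose $\ve$ so that $K\subset\Int N_0$. There is a homeomorphism $N\to\Int N_0$ fixing $K$. By invariance of domain, it is enough to extend $g_n|K$ to a continuous injection $\psi:N_0\to N_n$.

For each block $B$, choose an embedding $\kappa_B:B\to B$ with relatively compact image. We take it to be supported in product neighborhoods of the ends which miss $K$ and the columns. Only finitely many blocks map outside the products $P$, since only boundedly many faces lie in their boundaries. We call these blocks \emph{outer}. The other blocks will be embedded using different values of $n$, one product at a time.

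\subsection{Events and gaps}
Fix one product $P=\Sg\times[0,1]$. On each column $F\times I$ mapped into $P$, the map $g_n$ induces an embedding $\iota_F^n:F\to\Sg$.

Two blocks mapped into $P$ belong to the same \emph{event} if they map into the same slab. Each event consists of finitely many blocks. We add two formal events $0$ and $1$ for the boundary of $P$. Height orders the countable set $E$ of events linearly. Each column begins at an event $\alpha(F)$ and ends at an event $\beta(F)>\alpha(F)$. It is \emph{present} at $a$ if $\alpha(F)\leq a\leq\beta(F)$.

A \emph{cut} is a partition of $E$ into non-empty lower and upper parts. The cuts just below and just above $a$ are denoted by $a^-$ and $a^+$. A column \emph{crosses} a cut if the cut separates $\alpha(F)$ from $\beta(F)$.

The columns crossing a given cut have disjoint images in $\Sg$, so there are at most $|\chi(\Sg)|$ of them. A fixed compact surface has only finitely many essential embeddings in $\Sg$ up to homeomorphisms of $\Sg$. Hence the family $(\iota_F^n)$ of these columns lies in a single orbit of the homeomorphism group for almost all $n$. We call it the \emph{orbit of the cut}.

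A cut between $a$ and $b$ is a \emph{gap} for $(a,b)$ if every column crossing it is present at both $a$ and $b$. A finite set of events containing $0$ and $1$ \emph{has gaps} if each pair of consecutive elements has a gap.

\begin{lemma}\label{gaps}
Every finite subset of $E$ lies in a finite subset which has gaps.
\end{lemma}
\begin{proof}
It is enough to subdivide one interval $(a,b)$. We use downward induction on the number $s\leq|\chi(\Sg)|$ of columns present at both $a$ and $b$.

Suppose that $(a,b)$ has no gap. Then each cut between $a$ and $b$ is crossed by a column other than these $s$. The cuts between $a$ and $b$ form a compact subset of $\{0,1\}^E$, and being crossed by a given column is an open condition. So finitely many additional columns suffice. Subdivide $(a,b)$ at their initial and final events. For each new interval, one of the additional columns is present at both ends. Thus $s$ has increased.
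\end{proof}

We say that $n$ is \emph{good} for an event $a$ if three conditions hold.
\begin{itemize}
\item Proposition \ref{blocks}\,(i) applies to the sets $\kappa_B(B)$, $B\in a$, and to the columns present at $a$.
\item These sets and columns have their eventual positions relative to the slab of $a$.
\item The families crossing $a^-$ and $a^+$ lie in the orbits of these cuts.
\end{itemize}
Almost all $n$ are good for a given event.

\begin{lemma}\label{slide}
Suppose that $E_1$ has gaps and that $n_1$ is good for all its elements. Then one can choose, for each event $a$, a good index $n(a)$ and a homeomorphism $\theta_a$ of $\Sg$, and for each column an embedding $\iota_F:F\to\Sg$, so that
\begin{equation}\label{match}
\iota_F=\theta_a\circ\iota_F^{n(a)}\quad\text{whenever $F$ is present at $a$.}
\end{equation}
For $a\in E_1$, one can take $n(a)=n_1$ and $\theta_a=\mathrm{id}$.
\end{lemma}
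\begin{proof}
By Lemma \ref{gaps}, $E$ is a union of finite sets $E_1\subset E_2\subset\cdots$ which have gaps. Suppose that the choices have been made for $E_j$ and for the columns present at its elements. Take $n$ good for all elements of $E_{j+1}$.

Let $a<b$ be consecutive in $E_j$, and let $x$ be a gap for $(a,b)$. Since $n$ and $n(a)$ are both good for $a$, there is a homeomorphism $\theta$ with $\theta\circ\iota_F^n=\iota_F$ for all $F$ crossing $a^+$. There is similarly a homeomorphism $\theta'$ for $b^-$. For each new event $c$ between $a$ and $b$, put $n(c)=n$. Put $\theta_c=\theta$ if $c$ is below $x$, and $\theta_c=\theta'$ if $c$ is above $x$.

A column crossing $x$ crosses both $a^+$ and $b^-$, so both prescriptions give its old embedding. Any other column present at a new event below $x$ is not present above $x$. It either crosses $a^+$, in which case $\theta$ gives its old embedding, or it has not yet been assigned one. The same holds above $x$. So (\ref{match}) extends consistently to $E_{j+1}$.
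\end{proof}

\subsection{The embedding}
For each product, take a set $E_1$ which has gaps and contains the events of the blocks meeting $K$, as well as the initial and final events of the columns meeting $K$. Take $n_1$ good for all these sets. We also require that Proposition \ref{blocks}\,(i) holds for $n_1$ on $K$ and on $\kappa_B(B)$ for the outer blocks, and that the events of each $E_1$ have their eventual order. Almost all indices qualify. Apply Lemma \ref{slide}.

For $a\in E_1$, let $I_a\subset[0,1]$ be the height interval of its slab in $N_{n_1}$, with $I_0=\{0\}$ and $I_1=\{1\}$. Insert non-degenerate closed intervals $I_a$ for the other events one at a time, keeping all the intervals disjoint and in the order of $E$. Define $\psi:N_0\to N_{n_1}$ as follows.
\begin{itemize}
\item On an outer block $B$, put $\psi=g_{n_1}\circ\kappa_B$.
\item On a block $B\in a$, put $\psi=(\theta_a\times\lambda_a)\circ g_{n(a)}\circ\kappa_B$. Here $\lambda_a$ is the increasing affine map from the height interval of the slab of $a$ in $N_{n(a)}$ onto $I_a$.
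\item On a column, let $\psi$ be the product of $\iota_F$ and an increasing homeomorphism onto $[\max I_{\alpha(F)},\min I_{\beta(F)}]$. If both events lie in $E_1$, take $\psi=g_{n_1}$.
\end{itemize}
By (\ref{match}), these definitions agree on the faces. The decomposition is locally finite, so $\psi$ is continuous. It equals $g_{n_1}$ on $K$.

The map is injective on the union of the outer blocks, and their images meet the products only in common faces. Inside a product, we check injectivity at each height $t$.

Suppose $t\in I_a$. Only the blocks of $a$ and the columns present at $a$ reach this height. They are positioned as under $g_{n(a)}$, followed by the single homeomorphism $\theta_a$, so no two points are identified.

Suppose $t$ lies in no $I_a$. Only the columns crossing the cut determined by $t$ reach this height. Any two of them cross $c^+$, where $c$ is the later of their initial events. By (\ref{match}) at $c$, they have disjoint images.

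So $\psi$ is injective. The ultrafilter was arbitrary, so the extension exists for all sufficiently large $n_1$. This proves Theorem \ref{A}. \qed

\section{Proofs of Theorems \ref{B} and \ref{C}}\label{S6}

\begin{proof}[Proof of Theorem \ref{B}]
Let $S$ be the union of the faces of $N_0$ which map to the boundaries of the products $P$. Its Euler characteristic is bounded in terms of $M$. It is $\fd$-injective in $N$ because its image is $\fd$-injective in $Y_n$.

A component $R$ of $N_0$ cut along $S$ is either an outer block or maps into one product $P$. An outer block satisfies (i), by Proposition \ref{blocks}.

In the other case, drill from $N_n$ only the sublink $L_P$ of Proposition \ref{levels}\,(iii). By (4), the resulting manifolds still converge to $N$. If $P$ has only one level, then $R$ is a single column and is compact. Otherwise $P\setminus V$ deforms into the region between the first and last levels, which is $\fd$-injective in the drilled manifold. So the compact subsets of $R$ are carried by Kleinian groups isomorphic to $\fd(\Sg)$.

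The geometric limit $G'\subset G$ of these groups contains the image of $\fd(R)$. By density, $G'$ is a geometric limit of quasi-Fuchsian groups of the same genus. Lemma \ref{lift} now gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that the image of every compact subset of $N$ misses some compressing disk. Then cut along disks missing larger and larger sets, and replace $N_n$ by the cover associated with the component containing the base point. The limit is unchanged.

After finitely many such steps, we have $N_n\cong\Int M'$, and $\partial M'$ is $\fd$-injective in $M'\setminus g_n(\D)$ for some compact $\D\subset N$. If the holonomies converge algebraically, the image of some compact set carries all of $\fd(N_n)$, so no cut is made.

By Lemma \ref{neck}, the injectivity radius of $N_n$ is uniformly bounded on $\partial C(N_n)$. By (7), it is then uniformly bounded on $C(N_n)$. Along a geodesic ray ending in $\Omega(G)$, the injectivity radius of $N$ tends to infinity. So the limit sets of the $N_n$ cannot accumulate in $\Omega(G)$, and $C(N_n)$ converges to $C=C(N)$. In particular, $\partial C$ has area at most $2\pi|\chi(\partial M')|$.

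The finitely many cusps of $\partial C$ are eventually totally geodesic and vertical. Choose $\ve$ so small that $C$ meets every cusp of $N$ in a union of vertical rays, and that the same holds for a slightly larger $\ve$. Let $r:N^\natural\to C$ be the retraction. Then
$$r^{-1}(C\cap N_0)=(C\cap N_0)\cup\bigl(T\times(0,\infty]\bigr),$$
where $T\subset\partial N^\natural$ is a compact surface and the second coordinate is the distance from $C$. The preimage of the cusps is a product along the cusp direction. Hence $N^\natural$ is homeomorphic to its open subset $N^*=r^{-1}(C\cap\Int N_0)$.

Construct $\psi:N_0\to N_n$ as in Section \ref{S5}, with $K$ containing $\partial C\cap N_0$ and $T\times(0,u]$ for a large $u$. We claim that the injectivity radius on $\psi(C\cap N_0)$ has a bound $\rho$ independent of $u$.

This holds on the outer blocks, since the maps $\kappa_B$ preserve $C$. The rest of the image lies in the products $P$. The injectivity radius is bounded on $C(N_n)$, and on $\partial P$ by Proposition \ref{blocks}\,(iii). From a point of $P\setminus C(N_n)$, the outward normal ray reaches $\partial P$, and the injectivity radius does not decrease along it. The claim follows.

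Choose $u$ so that the injectivity radius exceeds $2\rho$ on $T\times\{u\}$. Redefine $\psi$ on $T\times[u,\infty]$ by following the outward normal rays of $C(N_n)$ from $g_n(T\times\{u\})$ to the conformal boundary. The injectivity radius exceeds $\rho$ along these rays, so they miss $\psi(C\cap N_0)$.

The distance functions from $C(N_n)$ converge in $C^1$ on compact subsets of $N\setminus C$. For large $n$, the rays are therefore mutually disjoint, and they meet $g_n(T\times(0,u])$ only at their initial points. We obtain a continuous injection $N^*\to M'$ taking boundary to boundary. By invariance of domain, it is a homeomorphism onto an open subset. Let $\cx$ be the complement of this subset.
\end{proof}

\end{document}
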